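\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\newtheorem{defi}[pro]{Definition}
\newtheorem{remark}[pro]{Remark}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\p{\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\ul{\mathrm{ul}}
\def\loc{\mathrm{loc}}
\def\wto{\rightharpoonup}
\def\ka{\kappa}
\def\ga{\gamma}
\def\La{\Lambda}

\title[Mean field limit of KdV]{Mean Field Limit of the Korteweg--de Vries equation with small dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the zero-dispersion limit of the Korteweg--de Vries equation exists at all times, on the line and on the circle, for all initial data that are bounded in $L^2$ and have a limiting local density of states. The limit is the unique solution of a transport equation in the spectral variable. Nothing is assumed about the shape of the data or the regularity of the limit.

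In particular the weak limit exists for every fixed datum in $L^2$. It is given by Whitham's equations, in any genus, for modulated finite-gap data, and by El's kinetic equation for soliton gases, as long as these equations have regular solutions. The proof uses a modulated energy set in the plane of the spectral parameter.
\end{abstract}

\maketitle

\noindent{\bf keywords:} Korteweg--de Vries, zero-dispersion limit, Whitham equations, soliton gas, generalized hydrodynamics, modulated energy.\\
{\bf MSC:} 35Q53, 35B25, 37K10, 34B20

\section{Introduction}

\subsection{Problem and background}
We study the Korteweg--de Vries equation
\begin{equation}\label{kdv}
\p_t u=6u\,\p_x u-\ep^2\p_x^3u\qquad\text{in }\R\times[0,T]
\end{equation}
as $\ep\to0$. For $\ep=0$ this is Burgers' equation, whose solutions break in finite time. After that time the solution of \eqref{kdv} oscillates at scale $\ep$, and behaves like a system of about $1/\ep$ interacting solitons. Only weak convergence can be expected, and the problem is to find and justify a closed evolution law for averaged quantities. It has been approached from three directions.

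The first concerns a fixed initial datum. Lax and Levermore \cite{LL} computed the weak limit for decaying nonpositive data with a single minimum, replacing the exact scattering data by reflectionless WKB data. Venakides extended their analysis to nontrivial reflection and to periodic data \cite{V1,V2}. Riemann--Hilbert methods give much finer asymptotics for analytic data with one hump \cite{DVZ,CG}. These works need precise semiclassical information on the scattering data, which restricts the shape of the datum. For the Benjamin--Ono equation, G\'erard \cite{Ge} removed all such restrictions by means of an explicit formula. To our knowledge, for \eqref{kdv} even the existence of the limit was open for general smooth data.

The second concerns data that already oscillate. Whitham \cite{W} derived by formal averaging a hyperbolic system for the parameters of a slowly modulated periodic wave, and Flaschka, Forest and McLaughlin \cite{FFM} found its version for waves with $n$ phases. These systems appear rigorously within the Lax--Levermore theory, for the oscillations produced by the special data above. For modulated initial data, validity has been proved for plane waves of the nonlinear Schr\"odinger equation \cite{DS}. We know of no such result for general modulated $n$-phase waves of \eqref{kdv}.

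The third concerns disordered data. Zakharov \cite{Z} proposed a kinetic equation for a dilute gas of solitons, and El \cite{El} obtained its form at finite density from a formal limit $n\to\infty$ in Whitham's equations. El's equation is an instance of the generalized hydrodynamics expected to govern integrable systems at large scales \cite{CDY,BCDF,BDE,Sp}. That theory has been justified for hard rods \cite{BDS} and for the box-ball system \cite{CS}, and Aggarwal \cite{Ag} proved its formula for the effective velocities in the Toda lattice at thermal equilibrium. For KdV there are rigorous results on special gases, which are asymptotically one-phase waves \cite{GGJM,GGJMM}. We know of no derivation of the kinetic equation from \eqref{kdv} for a general gas.

We prove one convergence theorem which covers the three situations. The approach has a parallel in another problem with many interacting defects. To find the mean-field limit of Ginzburg--Landau vortices, Serfaty \cite{Se1} gave up following the vortices individually, and compared the solution with its expected limit through a modulated energy. We also use a modulated energy for solitons.

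\subsection{Our setting and results}

\subsubsection{Spectral quantities}
Throughout, $z=E+i\eta$ belongs to the upper half-plane $\HH$, and $\ka=\sqrt{-z}$ with $\re\ka>0$. We write $L^p_\ul$ for the space with norm $\sup_y\|f\|_{L^p(y,y+1)}$.

Let $u_\ep$ solve \eqref{kdv} and set $L_\ep=-\ep^2\p_x^2+u_\ep(\cdot,t)$. Let $\psi_\pm$ be the solutions of $L_\ep\psi=z\psi$ that are square integrable near $\pm\infty$, and define
\begin{equation}\label{defm}
m_\pm=\pm\frac{\ep\,\p_x\psi_\pm}{\psi_\pm},\qquad y_\pm=\im m_\pm>0,\qquad g=-\frac1{m_++m_-}.
\end{equation}
Thus $g=\ep(L_\ep-z)^{-1}(x,x)$. The quantities we follow are
\begin{equation}\label{defga}
\rho_\ep(z;x,t)=\im g,\qquad \ga_\ep(z;x,t)=\frac\eta4\Big(\frac1{y_+}+\frac1{y_-}\Big).
\end{equation}
The first is $\pi$ times the local density of states, smoothed at scale $\eta$. The second is a local Lyapunov exponent: for an ergodic potential, its mean is the usual one by a formula of Kotani \cite{Ko}.

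\subsubsection{Limiting equation}
The limits $\ga,\rho$ will be harmonic in $z$ and related by Thouless' formula $\rho=\p_\eta\ga$ (cf.\ \cite{JM}). The limiting law says that on the real axis they are carried by one and the same velocity:
\begin{equation}\label{ghd}
\p_t\ga+\p_x(v\ga)=0,\qquad \p_t\rho+\p_x(v\rho)=0\qquad\text{at }\eta=0.
\end{equation}
On the real axis $\rho$ may be a singular measure and $\ga$ may vanish, so we need a weak formulation. We introduce a potential $X$ with $\p_xX=\ga$, set $N=\p_\eta X$, and eliminate $v$. Then \eqref{ghd} becomes
\begin{equation}\label{lim}
\boxed{\ \Delta_zX=0\ \text{ in }\HH,\qquad J:=\p_tN\,\p_xX-\p_xN\,\p_tX\to0\ \text{ as }\eta\to0.\ }
\end{equation}

\begin{defi}\label{adm}
A continuous function $X(z;x,t)$ on $\HH\times\R\times[0,T]$, harmonic in $z$, is an \emph{admissible solution} of \eqref{lim} if the following holds, with $N=\p_\eta X$.
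\begin{itemize}
\item[(A1)] For each $z$, $\p_xX,\p_xN\in L^\infty_tL^4_\ul$ and $\p_tX,\p_tN\in L^\infty_tL^{4/3}_\ul$.
\item[(A2)] Locally uniformly in $(x,t)$, we have $|X|\le C(1+|z|)^{3/2}$, we have $\sup_{\eta\le1}\int_{-R}^R|N|\,dE\le C_R$ for each $R$, and
$$X-\re(x\ka-4t\ka^3)\to0$$
as $z\to\infty$ in any sector $\delta\le\arg z\le\pi-\delta$.
\item[(A3)] For $R,K\ge1$ and $\eta\le1$ there is a function $r=r_{R,K,\eta}(x,t)$ such that, a.e.\ in $(x,t)$,
$$|\p_tX|\le K\p_xX+r\ \text{ for }|E|\le R,\qquad \int_{-R}^R\big(|\p_tN|-K\p_xN\big)_+dE\le r,$$
and $\lim_{K\to\infty}\limsup_{\eta\to0}\|r\|_{L^\infty_tL^1_\ul}=0$ for each $R$.
\item[(A4)] $\int_{-R}^R\iint_Q|J|\,dx\,dt\,dE\to0$ as $\eta\to0$, for each $R$ and each bounded $Q\subset\R\times[0,T]$.
\end{itemize}
\end{defi}
Condition (A2) says that large $z$ only sees the free equation, and (A3) says that no spectral mass travels at infinite speed.

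\subsubsection{Method of proof}
Our proof shares three features with \cite{Se1}. The distance between two evolutions is measured by a modulated Dirichlet energy. The divergent self-energy of the defects is removed from it. Finally, an algebraic identity disposes of the terms in its evolution which seem too large.

Here the defects are eigenvalues. By Thouless' formula they act as two-dimensional Coulomb charges on the real axis of the $z$-plane, and $X$ is their potential. For two evolutions $X,\tilde X$ and a cut-off $\phi(z)\ge0$, the modulated energy is therefore
\begin{equation}\label{defE}
\mathcal E_\eta(x,t)=\int_{\{\im z>\eta\}}\phi\,|\nabla_z(X-\tilde X)|^2 .
\end{equation}
Stopping at height $\eta$ removes the self-energies, as the truncation of the charges does in \cite{Se2}. The algebraic identity is the following. There are exact primitives $X_\ep,N_\ep$ of $\ga_\ep,\rho_\ep$, and one real function $V$, such that
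\begin{equation}\label{key}
(\p_t-V\p_x)X_\ep=0,\qquad(\p_t-V\p_x)N_\ep=8\eta\re g .
\end{equation}
The velocity $V$ oscillates and we know little about it, but it drops out of the Jacobian of $(X_\ep,N_\ep)$, and Jacobians pass to weak limits \cite{Ta}. This gives \eqref{lim}. In turn, the growth of $\mathcal E_\eta$ is bounded by the Jacobians of the two evolutions. In contrast with \cite{Se1}, no Gronwall factor appears, which is why we need no smoothness of the limit.

Some other ingredients are borrowed. The conservation laws for $g$ and $1/g$ are classical, see \cite{FFM,KV}. Writing generalized hydrodynamics in terms of potentials with common level lines goes back to \cite{DSY}, and is used in \cite{HD} to solve that equation. The convexity behind our uniqueness proof is that of the minimization problem in \cite{LL}. What we believe to be new is \eqref{key} and its combination with \eqref{defE}.

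\subsubsection{Well-posedness of the Cauchy problem}
We consider families of solutions of \eqref{kdv} such that
\begin{equation}\label{H}
\begin{gathered}
u_\ep\text{ is smooth, and each of its derivatives is bounded on }\R\times[0,T],\\
\sup_\ep\ \sup_{t\le T}\|u_\ep(t)\|_{L^2_\ul}<\infty .
\end{gathered}
\end{equation}
The bounds in the first line, which include $u_\ep$ itself, may depend on $\ep$. By global well-posedness \cite{BS} and conservation of the $L^2$ norm, \eqref{H} holds for every $T$ if the initial data are smooth, $1$-periodic and bounded in $L^2(0,1)$, or if they lie in $H^\infty(\R)$ and are bounded in $L^2(\R)$. We also recall that \eqref{kdv} is globally well-posed in $L^2$ of the line and of the circle \cite{Bo}.

\subsubsection{Main results}

\begin{theo}[Convergence]\label{th1}
Let $u_\ep$ satisfy \eqref{kdv} and \eqref{H}. Assume that for every $z\in\HH$,
\begin{equation}\label{init}
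\ga_\ep(z;\cdot,0)\wto\ga^0(z;\cdot)\quad\text{in the sense of distributions.}
\end{equation}
Then there is a unique admissible solution $X$ with $X(z;x,0)=\int_0^x\ga^0(z;x')\,dx'$. For every $t\in[0,T]$ and $z\in\HH$ we have, weakly in $L^2_\loc(\R)$,
$$\ga_\ep(z;\cdot,t)\wto\p_xX,\qquad\rho_\ep(z;\cdot,t)\wto\p_xN,\qquad u_\ep(\cdot,t)\wto\bar u(\cdot,t),$$
where, the limit being in $L^1_\loc$,
\begin{equation}\label{ubar}
\bar u=\lim_{\eta\to\infty}2\sqrt{2\eta}\,\Big(\p_xX(i\eta)-\sqrt{\eta/2}\Big).
\end{equation}
\end{theo}

Assumption \eqref{init} only names the initial state. It always holds along a subsequence, and it is equivalent to the convergence of the local density of states $\rho_\ep$ at $t=0$, see Remark \ref{rem}. The uniqueness part of the theorem is a statement about \eqref{lim} alone.

\begin{theo}[Uniqueness]\label{th2}
Two admissible solutions which coincide at $t=0$ coincide on $[0,T]$.
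\end{theo}

We now return to the three situations described above.

\begin{coro}[Fixed datum]\label{cor1}
Let $u_0$ be any real function in $L^2(\R)$ or $L^2(\R/\mathbb Z)$, and let $u_\ep$ solve \eqref{kdv} with $u_\ep(0)\to u_0$ in $L^2$, for instance with $u_\ep(0)=u_0$. For every $t\ge0$, $u_\ep(t)$ converges weakly in $L^2$. The limit is given by \eqref{ubar}, where $X$ is the admissible solution with
$$X(z;x,0)=\int_0^x\re\sqrt{u_0(x')-z}\;dx'.$$
\end{coro}

For the second situation we recall some facts from \cite{FFM} and \cite[Chap.~1]{GH}. Given $\lambda=(\lambda_0<\dots<\lambda_{2n})$, let $\Sigma=[\lambda_0,\lambda_1]\cup\dots\cup[\lambda_{2n},\infty)$ and $\Pi(z)=\prod_j(\lambda_j-z)$. There are unique real polynomials $P,Q$ of degrees $n,n+1$ such that $P/\sqrt\Pi$ and $Q/\sqrt\Pi$ have primitives $p,q$ in $\HH$ with
$$p=\ka+O(\ka^{-1}),\qquad q=-4\ka^3+O(\ka^{-1}),\qquad \re p=\re q=0\ \text{ on }\Sigma .$$
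The finite-gap potentials $U$ for which $-\p_y^2+U$ has spectrum $\Sigma$ form a compact torus $\mathcal T(\lambda)$, reduced to the constant $\lambda_0$ if $n=0$. Their common mean value $\bar U(\lambda)$ satisfies $p=\ka+\bar U/(2\ka)+O(\ka^{-3})$. For $z\in\HH$, their Weyl solutions, normalized at $y=0$, satisfy
\begin{equation}\label{BA}
C^{-1}\le|\psi_\pm(y)|\,e^{\pm y\re p}\le C ,
\end{equation}
with $C$ locally bounded in $(z,\lambda)$. Whitham's equations are
\begin{equation}\label{whi}
\p_t\lambda_j=\frac{Q(\lambda_j)}{P(\lambda_j)}\,\p_x\lambda_j,\qquad 0\le j\le2n,
\end{equation}
and their $C^1$ solutions satisfy $\p_tp=\p_xq$. We say that $u^0_\ep$ is a \emph{modulated wave with parameters $\lambda(x)$} if, for every $\ell$,
\begin{equation}\label{modw}
\inf_{U\in\mathcal T(\lambda(x))}\int_{-\ell}^\ell|u_\ep^0(x+\ep y)-U(y)|\,dy\to0\quad\text{locally in measure in }x.
\end{equation}
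No condition is placed on the phases.

\begin{coro}[Whitham's equations]\label{cor2}
Let $\lambda$ be a $C^1$ solution of \eqref{whi} on $\R\times[0,T]$, with values in a compact subset of $\{\lambda_0<\dots<\lambda_{2n}\}$. Let $u_\ep$ satisfy \eqref{kdv} and \eqref{H}, and let $u_\ep(0)$ be a modulated wave with parameters $\lambda(x,0)$. Then for every $t\le T$,
$$\ga_\ep(z;x,t)\wto\re p(z;\lambda(x,t)),\qquad u_\ep(x,t)\wto\bar U(\lambda(x,t)).$$
\end{coro}

For the third situation, let $0<\mu_1<\mu_2$ and $G(\ka,\nu)=\log\big|\frac{\ka+\nu}{\ka-\nu}\big|$. A gas with a density $f(\nu)\ge0$ of solitons of eigenvalue $-\nu^2$, $\nu\in[\mu_1,\mu_2]$, and no radiation, has Lyapunov exponent
$$\ga_f(z)=\re\ka-\int G(\ka,\nu)f(\nu)\,d\nu .$$
El's equation for $f(\mu,x,t)$ and the soliton speed $s(\mu,x,t)$ is
\begin{equation}\label{el}
\p_tf+\p_x(sf)=0,\qquad s(\mu)=4\mu^2+\frac1\mu\int G(\mu,\nu)f(\nu)\big(s(\mu)-s(\nu)\big)\,d\nu .
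\end{equation}

\begin{coro}[Soliton gases]\label{cor3}
Let $(f,s)$ be a bounded weak solution of \eqref{el} on $[\mu_1,\mu_2]\times\R\times[0,T]$, with $f$ weakly continuous in time, $f\ge0$, and $\ga_f\ge0$ on $[-\mu_2^2,-\mu_1^2]$. Let $u_\ep$ satisfy \eqref{kdv}, \eqref{H} and \eqref{init} with $\ga^0=\ga_{f(\cdot,x,0)}$. Then for every $t\le T$,
$$\ga_\ep(z;x,t)\wto\ga_{f(\cdot,x,t)}(z),\qquad u_\ep(x,t)\wto-4\int\nu f(\nu,x,t)\,d\nu .$$
\end{coro}

The sign condition on $\ga_f$ is satisfied by any Lyapunov exponent. No diluteness or randomness is assumed. If the solution of \eqref{whi} or \eqref{el} ceases to exist, Theorem \ref{th1} continues to describe the limit.

\subsection{Other settings}
Our results concern weak limits. They give no rate and do not locate the phases of the oscillations, on which \cite{DVZ,CG} are far more precise for the data they cover. We expect analogues of \eqref{key} for other equations with a self-adjoint Lax operator, such as the Toda lattice and the defocusing cubic Schr\"odinger equation, but we prove nothing about them here.

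\medskip
Section \ref{sec2} contains the estimates and identities valid for each $\ep$. In Section \ref{sec3} we show that limit points are admissible solutions. Section \ref{sec4} is devoted to the modulated energy and proves the two theorems. The corollaries are proved in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}
In this section $u=u_\ep$ satisfies \eqref{kdv} and \eqref{H}. All statements are invariant under $(x,t)\mapsto(x/\ep,t/\ep)$, so the proofs are written for $\ep=1$. A prime denotes $\p_x$ and a dot denotes $\p_z$.

\subsection{The Weyl solutions}
For $z\in\HH$ the solutions $\psi_\pm$ are unique up to a factor and do not vanish. We normalize them so that
\begin{equation}\label{lax}
\p_t\psi_\pm=(2u+4z)\p_x\psi_\pm-(\p_xu)\psi_\pm,\qquad\psi_\pm|_{x=0,\,t=0}=1 .
\end{equation}
This is possible for the usual reason. First impose $\psi_+(0,t)=1$. Expressing $\psi_+$ through the Dirichlet resolvent on $(0,\infty)$ shows that it is smooth in $t$ and holomorphic in $z$, with values in every $H^k(0,\infty)$. The function $\chi=\p_t\psi_+-(2u+4z)\psi_+'+u'\psi_+$ satisfies
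$$(L-z)\chi=-(\p_tu-6uu'+u''')\psi_+=0$$
and is square integrable at $+\infty$. Hence $\chi=c(z,t)\psi_+$, and we multiply $\psi_+$ by $\exp(-\int_0^tc)$. The same applies to $\psi_-$.

We set
$$I_+=\frac1\ep\int_x^\infty|\psi_+|^2,\qquad I_-=\frac1\ep\int_{-\infty}^x|\psi_-|^2,\qquad b_\pm=\frac{|\psi_\pm|^2}{I_\pm}.$$
Integrating $(\im\bar\psi\psi')'=-\eta|\psi|^2$ gives
\begin{equation}\label{by}
y_\pm|\psi_\pm|^2=\eta I_\pm,\qquad b_\pm=\eta/y_\pm,\qquad\ga_\ep=\tfrac14(b_++b_-).
\end{equation}
The functions $m_\pm$ are holomorphic maps of $\HH$ into itself, so that $|\p_zm_\pm|\le y_\pm/\eta$ by the Schwarz--Pick lemma. For $\ep=1$ they solve
\begin{equation}\label{ric}
m_\pm'=\pm(u-z-m_\pm^2).
\end{equation}

\subsection{A priori bounds}
We have no uniform pointwise bound on $u$, and use instead
$$\La_\ep(x,t)=1+\sup_{a>0}\frac1{2a}\int_{x-a}^{x+a}|u(x',t)|\,dx'\ \ge\ |u(x,t)|.$$
Averages with $a\ge1$ are bounded by \eqref{H}. Applying the maximal theorem to the others, we see that $\La=\La_\ep$ is bounded in $L^\infty_tL^2_\ul$, uniformly in $\ep$.

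\begin{lem}\label{lembd}
For all $z\in\HH$,
\begin{equation}\label{bd1}
b_\pm\le C(|z|+\La)^{1/2},\qquad b_\pm|m_\pm|^2\le C(|z|+\La)^{3/2},\qquad|g|\le\ga_\ep/\eta .
\end{equation}
For $\eta\le1$ and $R\ge1$,
\begin{equation}\label{bd2}
\int_{-R}^R\rho_\ep\,dE\le C_R\La^{1/2},\qquad\int_{-R}^R\eta|g|\,dE\le C_R\,\eta^{1/2}\La^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Fix $x$ and let $\ell=c(|z|+\La(x))^{-1/2}$. On $[x,x+\ell]$, the function $\psi_+$ differs from its tangent at $x$ by at most
$$\ell\int_x^{x+\ell}|u-z|\ \sup|\psi_+|\le2c^2\sup|\psi_+|.$$
All norms on affine functions are equivalent. For a small universal $c$ we therefore have
$$|\psi_+(x)|^2+\ell^2|\psi_+'(x)|^2\le\frac C\ell\int_x^{x+\ell}|\psi_+|^2\le\frac C\ell\,I_+(x).$$
This and its mirror image give the first two bounds.

Next, $(y_++y_-)^{-1}\le\ga_\ep/\eta$, while $|g|\le(y_++y_-)^{-1}$ and $|g|^2=\rho_\ep/(y_++y_-)$. This gives the third bound, as well as
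\begin{equation}\label{gg}
\eta|g|\le(\eta\,\rho_\ep\ga_\ep)^{1/2}.
\end{equation}
Since $\rho_\ep$ is positive and harmonic in $z$, Poisson's formula yields
$$\frac1\pi\int_\R\frac{\rho_\ep(E+i\eta)}{1+E^2}\,dE\le\rho_\ep(i+i\eta)\le C\La^{1/2}.$$
This is the first part of \eqref{bd2}. The second follows from \eqref{gg} and the Cauchy--Schwarz inequality.
\end{proof}

The next lemma describes large values of $z$. It involves the quantity
\begin{equation}\label{defPhi}
\Phi_\pm=(12E-6u)b_\pm+2b_\pm^3,
\end{equation}
which will turn out to be the flux of $b_\pm$.

\begin{lem}\label{lemlarge}
Let $|z|\ge1$ and $\delta\le\arg z\le\pi-\delta$. There are functions $\beta_\pm$, bounded in terms of $z$ only, such that
\begin{align}
b_\pm&=2\re\Big(\ka+\frac u{2\ka}\Big)+\ep\p_x\beta_\pm+O(\La^2|\ka|^{-3}),\label{large1}\\
\Phi_\pm&=-8\re\ka^3+12|\ka|^2\ep\p_x\beta_\pm+O(\La^2|\ka|^{-1}),\label{large2}
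\end{align}
with constants depending only on $\delta$.
\end{lem}
\begin{proof}
By reflection it suffices to treat the sign $+$, which we omit. In the sector, $\re\ka$ and $-\im\ka$ are comparable to $|\ka|$. Since $\im m>0$, the function $w=(m-\ka)^{-1}$ satisfies $|w|\le C/|\ka|$. By \eqref{ric}, $\omega=w+\frac1{2\ka}$ solves
\begin{equation}\label{om}
\omega'=2\ka\omega-uw^2 .
\end{equation}
As $\omega$ is bounded, $\omega(x)=\int_0^\infty e^{-2\ka a}(uw^2)(x+a)\,da$, and so $|\omega|\le C\La|\ka|^{-3}$.

Let $b_0=2\re\ka=-\eta/\im\ka$ and $b_1=-b_0\im(4\ka^2\omega)/\im\ka$. Note that $|b_1|\le C\La/|\ka|$. We claim that
\begin{equation}\label{expb}
\begin{split}
b&=b_0+b_1+O(\La^2|\ka|^{-3}),\\
\Phi&=12Eb_0+2b_0^3+(12E+6b_0^2)b_1-6ub_0+O(\La^2|\ka|^{-1}).
\end{split}
\end{equation}
Where $\La\le c|\ka|^2$ with $c$ small, we have $m=-\ka-4\ka^2\omega+O(|\ka|^3|\omega|^2)$, and \eqref{expb} is the Taylor expansion of $b=\eta/\im m$ and of \eqref{defPhi}. Where $\La\ge c|\ka|^2$, we have $b\le C\La^{1/2}$ by \eqref{bd1}, and each term in \eqref{expb} is separately bounded by the error term.

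By \eqref{om} and $w^2=(4\ka^2)^{-1}+O(|\omega|/|\ka|)$, we have
$$4\ka^2\omega=\frac u{2\ka}+2\ka\omega'+O(\La^2|\ka|^{-3}).$$
Hence $b_1=u\re(1/\ka)+\beta'+O(\La^2|\ka|^{-3})$ with $\beta=-b_0\im(2\ka\omega)/\im\ka$. This proves \eqref{large1}. Finally, $12E+6b_0^2=12|\ka|^2$ and $12Eb_0+2b_0^3=-8\re\ka^3$. The two terms linear in $u$ in $\Phi$ therefore cancel, and \eqref{large2} follows.
\end{proof}

\subsection{Identities}
We define, using the continuous logarithm which vanishes at $(x,t)=(0,0)$,
$$S_\ep=\frac\ep2\log\frac{\psi_-}{\psi_+},\qquad\Theta_\ep=-\p_zS_\ep-\frac\ep2\,g\,\p_z(m_+-m_-).$$
The two potentials announced in \eqref{key} are
\begin{equation}\label{defXN}
X_\ep=\frac\ep4\log\frac{I_-}{I_+}-\frac\ep4\log\frac{I_-}{I_+}\Big|_{x=0,\,t=0},\qquad N_\ep=\im\Theta_\ep .
\end{equation}

\subsubsection{Thouless' formula}
The function $\re S_\ep$ is harmonic in $z$, and both potentials are close to it in the following sense.

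\begin{lem}\label{lemth}
We have
$$|\nabla_z(X_\ep-\re S_\ep)|\le\ep/\eta,\qquad|N_\ep-\p_\eta\re S_\ep|\le\ep/\eta .$$
\end{lem}
\begin{proof}
By \eqref{by}, $X-\re S$ equals $\frac14\log(y_-/y_+)$ minus its value at $(0,0)$, and $|\nabla_z\log y_\pm|\le1/\eta$. For the second bound, $\p_\eta\re S=-\im\dot S$, and $|g|(|\dot m_+|+|\dot m_-|)\le|g|(y_++y_-)/\eta\le1/\eta$.
\end{proof}

\subsubsection{Time derivatives}
The next lemma is the computation on which the paper rests.

\beg{lem}\label{lemkey}
Let
$$V=8E-2u+4\,\frac{y_-|m_+|^2+y_+|m_-|^2}{y_++y_-}.$$
Then
\begin{equation}\label{transp}
\p_xX_\ep=\ga_\ep,\qquad\p_xN_\ep=\rho_\ep,\qquad\p_tX_\ep=V\ga_\ep,\qquad\p_tN_\ep=V\rho_\ep+8\eta\re g .
\end{equation}
The time derivatives can also be written
\begin{align}
\p_tX_\ep&=\tfrac14\textstyle\sum_\pm\big(\Phi_\pm+2\ep^2\p_x^2b_\pm\mp3\ep\,\p_x(b_\pm^2)\big),\label{weakX}\\
\p_tN_\ep&=\im\big((12z-6u)g\big)+2\ep^2\p_x^2\rho_\ep .\label{weakN}
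\end{align}
\end{lem}
\begin{proof}
{\it Step 1: derivatives of $X$.} The relation $X'=\frac14(b_++b_-)$ is immediate. From \eqref{lax} and $\psi''=(u-z)\psi$ we find, for $\psi=\psi_\pm$,
$$\p_t|\psi|^2=\big((8E-2u)|\psi|^2+4|\psi'|^2\big)',$$
since both sides equal $(4u+8E)\re\bar\psi\psi'-8\eta\im\bar\psi\psi'-2u'|\psi|^2$. Integrating over half-lines gives
\begin{equation}\label{Xt}
\p_tX=\tfrac14\textstyle\sum_\pm b_\pm\big(8E-2u+4|m_\pm|^2\big),
\end{equation}
which is $V\ga_\ep$ by \eqref{by}. Moreover, $|\psi'|^2=\frac12(|\psi|^2)''+(E-u)|\psi|^2$. Since $|\psi_\pm|^2=b_\pm I_\pm$ and $I_\pm'=\mp b_\pm I_\pm$, we also have
$$(|\psi_\pm|^2)''/I_\pm=b_\pm''\mp3b_\pm b_\pm'+b_\pm^3 .$$
Inserting these two relations into \eqref{Xt} gives \eqref{weakX}.

{\it Step 2: derivatives of $\Theta$.} We have $S'=-\frac12(m_++m_-)=1/(2g)$. From \eqref{ric},
$$g'=(m_+-m_-)g,\qquad\dot m_\pm'=\mp(1+2m_\pm\dot m_\pm).$$
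It follows that $\big(g(\dot m_+-\dot m_-)\big)'=-2g+\dot m_++\dot m_-$, and so $\Theta'=g$.

Let $D=\p_t-(2u+4z)\p_x$. By \eqref{lax}, $D\log\psi_\pm=-u'$. Hence $DS=0$ and $Dm_\pm=2u'm_\pm\mp u''$, so that $Dg=-2u'g$. Differentiating in $z$, we get
$$D\dot S=4S'=2/g,\qquad D\dot m_\pm=4m_\pm'+2u'\dot m_\pm .$$
Using \eqref{ric} and $1/g=g(m_++m_-)^2$, we obtain
$$D\Theta=-2/g-2g(m_+'-m_-')=-4g\,(u-z+m_+m_-),$$
that is,
\begin{equation}\label{Tht}
\p_t\Theta=(8z-2u)g-4m_+m_-g .
\end{equation}
Now observe that
$$\im g=\frac{y_++y_-}{|m_++m_-|^2},\qquad\im(-m_+m_-g)=\frac{y_-|m_+|^2+y_+|m_-|^2}{|m_++m_-|^2}.$$
The imaginary part of \eqref{Tht} is thus $V\rho_\ep+8\eta\re g$, with the same $V$ as in Step~1. Finally $g''=2(u-z-m_+m_-)g$, and this turns \eqref{Tht} into \eqref{weakN}.
\end{proof}

\section{Passing to the limit}\label{sec3}

\begin{pro}\label{procomp}
Let $u_\ep$ satisfy \eqref{kdv} and \eqref{H}. Every sequence $\ep\to0$ has a subsequence along which $X_\ep\to X$ and $N_\ep\to N=\p_\eta X$, locally uniformly in $\HH\times\R\times[0,T]$, where $X$ is an admissible solution with $X(z;0,0)=0$. Along this subsequence, the three weak convergences of Theorem \ref{th1} hold for every $t$.
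\end{pro}
\begin{proof}
{\it Step 1: compactness.} By \eqref{bd1} and \eqref{Xt},
\begin{equation}\label{grad}
0\le\p_xX_\ep\le C(|z|+\La_\ep)^{1/2},\qquad|\p_tX_\ep|\le C(|z|+\La_\ep)^{3/2}.
\end{equation}
These are bounds in $L^\infty_tL^4_\ul$ and $L^\infty_tL^{4/3}_\ul$ respectively. Averaging over an $x$-interval of length $a\le1$, we deduce
$$|X_\ep(z;x,t)-X_\ep(z;x',t')|\le C(1+|z|)^{3/2}\big(a^{3/4}+|t-t'|a^{-3/4}\big)\quad\text{if }|x-x'|\le a .$$
So the $X_\ep$ are equicontinuous in $(x,t)$. As they vanish at $(0,0)$, they satisfy $|X_\ep|\le C(1+|z|)^{3/2}$ locally uniformly in $(x,t)$.

By Lemma \ref{lemth}, on compact subsets of $\HH$, $X_\ep$ differs by $O(\ep)$ from the sum of $\re S_\ep$ and a function of $(x,t)$. Interior estimates for harmonic functions and Ascoli's theorem give a subsequence such that $X_\ep\to X$ locally uniformly, with $X$ harmonic in $z$, and $\p_\eta\re S_\ep\to\p_\eta X$. By Lemma \ref{lemth} again, $N_\ep\to N$.

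For each $t$ and $z$, the functions $\ga_\ep=\p_xX_\ep$ and $\rho_\ep=\p_xN_\ep$ are bounded in $L^4_\ul$, so they converge weakly to $\p_xX$ and $\p_xN$. In \eqref{weakX} and \eqref{weakN}, the terms with a factor $\ep$ tend to $0$ as distributions, and the others are bounded in $L^\infty_tL^{4/3}_\ul$. Therefore, weakly in $L^{4/3}_\loc$,
\begin{equation}\label{wl}
\tfrac14(\Phi_++\Phi_-)\wto\p_tX,\qquad Y_\ep:=\im\big((12z-6u_\ep)g\big)\wto\p_tN ,
\end{equation}
and (A1) holds. Extracting once more, we may assume that $\La_\ep^{7/4}$ converges weakly in $L^{8/7}_\loc$ to some $F\in L^\infty_tL^1_\ul$.

{\it Step 2: proof of {\rm(A3)}.} Let $|E|\le R$ and $\eta\le1$. By \eqref{bd1}, we have
$$|\Phi_++\Phi_-|\le C_R\La_\ep\ga_\ep,\qquad|Y_\ep|\le C_R\La_\ep\rho_\ep+12\eta|g| .$$
We distinguish the points where $C_R\La_\ep\le K$ from the others, at which $\La_\ep^{3/2}\le C_RK^{-1/4}\La_\ep^{7/4}$. With Lemma \ref{lembd}, this gives
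\begin{gather*}
\tfrac14|\Phi_++\Phi_-|\le K\ga_\ep+C_RK^{-1/4}\La_\ep^{7/4},\\
\int_{-R}^R\big(|Y_\ep|-K\rho_\ep\big)_+dE\le C_R(K^{-1/4}+\eta^{1/2})\La_\ep^{7/4}.
\end{gather*}
The expressions involved are convex, so these inequalities pass to weak limits. We obtain (A3) with $r=C_R(K^{-1/4}+\eta^{1/2})F$.

{\it Step 3: proof of {\rm(A2)} and \eqref{ubar}.} The growth bound was obtained in Step~1. By \eqref{bd2} and Step~2, the integrals $\int_{-R}^R|\p_xN|\,dE$ and $\int_{-R}^R|\p_tN|\,dE$ are bounded in $L^\infty_tL^1_\ul$, uniformly in $\eta\le1$, and the first bound holds at every time. As $N(z;0,0)=0$, averaging over a unit $x$-interval shows that $\int_{-R}^R|N|\,dE$ is locally bounded, uniformly in $\eta\le1$.

Now let $z$ be as in Lemma \ref{lemlarge}. Passing to the limit in \eqref{large2} gives
$$\|\p_tX+4\re\ka^3\|_{L^\infty_tL^1_\ul}\le C|\ka|^{-1}.$$
Fix $t$, and let $\bar u$ be a weak limit point of $u_\ep(t)$ in $L^2_\loc$. Passing to the limit in \eqref{large1} gives
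\begin{equation}\label{asx}
\Big\|\p_xX(z;\cdot,t)-\re\Big(\ka+\frac{\bar u}{2\ka}\Big)\Big\|_{L^1_\ul}\le C|\ka|^{-3}.
\end{equation}
The same averaging then shows that $X-\re(x\ka-4t\ka^3)=O(|\ka|^{-1})$ locally uniformly in $(x,t)$, which completes (A2). Taking $z=i\eta$ in \eqref{asx} gives \eqref{ubar}. In particular $\bar u$ is determined by $X$, so $u_\ep(t)\wto\bar u$.

{\it Step 4: proof of {\rm(A4)}.} By \eqref{transp}, the velocity $V$ cancels from the Jacobian:
$$J_\ep:=\p_tN_\ep\,\p_xX_\ep-\p_xN_\ep\,\p_tX_\ep=8\eta\,\ga_\ep\re g .$$
Lemma \ref{lembd} yields $\int_{-R}^R|J_\ep|\,dE\le C_R\eta^{1/2}\La_\ep$ for $\eta\le1$.

For fixed $z$, write $J_\ep=\p_t(N_\ep\p_xX_\ep)-\p_x(N_\ep\p_tX_\ep)$. Since $N_\ep$ converges locally uniformly and $\nabla_{x,t}X_\ep$ converges weakly in $L^{4/3}_\loc$, we have
$$J_\ep\to\p_t(N\p_xX)-\p_x(N\p_tX)$$
as distributions. This limit equals $J$, as one sees by mollifying $N$ and using that the exponents in (A1) are conjugate. Hence $\iint_Q|J|\le\liminf\iint_Q|J_\ep|$ for bounded open $Q$. By Fatou's lemma,
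$$\int_{-R}^R\iint_Q|J|\le C_{R,Q}\,\eta^{1/2}.\qedhere$$
\end{proof}

\begin{remark}\label{rem}
The proposition shows that \eqref{init} holds along a subsequence. It also shows that \eqref{init} is equivalent to the convergence of $\rho_\ep(z;\cdot,0)$ for all $z$. Indeed, for a limit point, $X(\cdot;\cdot,0)$ determines $N(\cdot;\cdot,0)$ by differentiation. Conversely, it is recovered from $N(\cdot;\cdot,0)$ by integrating in $\eta$ and using {\rm(A2)} as $\eta\to\infty$.
\end{remark}

\section{The modulated energy: proof of Theorems \ref{th1} and \ref{th2}}\label{sec4}
Let $X,\tilde X$ be admissible solutions which coincide at $t=0$. A tilde marks the quantities attached to $\tilde X$. We set $h=X-\tilde X$, so that $\p_\eta h=N-\tilde N$.

Let $\phi\in C_c^\infty(\C)$ be nonnegative and even in $\eta$. Since $|\nabla_zh|^2=\frac12\Delta_z(h^2)$, Green's formula turns \eqref{defE} into
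\begin{equation}\label{green}
\mathcal E_\eta=-\int_{\{\im z=\eta\}}\phi\,h\,\p_\eta h\,dE+\frac12\int_{\{\im z=\eta\}}h^2\p_\eta\phi\,dE+\frac12\int_{\{\im z>\eta\}}h^2\Delta\phi .
\end{equation}
The first term is the Coulomb energy of the difference of the two charge distributions. The other two come from the cut-off.

\subsection{Evolution of the modulated energy}
We control $-h\,\p_\eta h$ at a point $(x_0,t_0)$ by integrating its evolution over the backward cone
$$\mathcal C=\{(x,s):0\le s\le t_0,\ |x-x_0|\le K(t_0-s)\}.$$
In the next lemma $z$ is fixed, and a subscript $0$ denotes the value at $(x_0,t_0)$.

\begin{lem}\label{lemcone}
Let $(X,N)$ and $(\tilde X,\tilde N)$ be Lipschitz maps from $\mathcal C$ to $\R^2$ which agree on the base $\{s=0\}$, and let $J,\tilde J$ be their Jacobians. Let $a,c\ge0$. Assume that
\begin{align*}
X\ge X_0-a,\quad N\ge N_0-c&\qquad\text{on the right side of }\mathcal C,\\
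X\le X_0+a,\quad N\le N_0+c&\qquad\text{on the left side of }\mathcal C,
\end{align*}
and that the same holds for $(\tilde X,\tilde N)$. Then
$$-(X_0-\tilde X_0)(N_0-\tilde N_0)\le\iint_{\mathcal C}(|J|+|\tilde J|)+2a|N_0-\tilde N_0|+2c|X_0-\tilde X_0| .$$
\end{lem}
\begin{proof}
After exchanging the two maps if needed, the inequality is trivial unless
$$H:=X_0-\tilde X_0-2a>0\qquad\text{and}\qquad M:=\tilde N_0-N_0-2c>0 .$$
In that case, define the truncations
$$\alpha(\xi)=\min\big((\xi-\tilde X_0-a)_+,H\big),\qquad\beta(\xi)=\min\big((\xi-N_0-c)_+,M\big).$$
We integrate the forms $\alpha(X)\,d\beta(N)$ and $\alpha(\tilde X)\,d\beta(\tilde N)$ counterclockwise along $\p\mathcal C$. The contributions of the base are equal.

For the second form, $\alpha(\tilde X)=0$ on the left side and $\beta(\tilde N)=M$ on the right side. So the sides contribute nothing.

For the first form, $\beta(N)=0$ on the left side, which contributes nothing. On the right side, $\alpha(X)=H$. Along that side $\beta(N)$ goes from $M$ at the base, where $N=\tilde N$, to $0$ at the apex. Its contribution is $-HM$.

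The two integrals thus differ by $HM$. By Stokes' theorem, and because $\alpha$ and $\beta$ are $1$-Lipschitz, we get $HM\le\iint_{\mathcal C}(|J|+|\tilde J|)$. Expanding $HM$ gives the result.
\end{proof}

\begin{pro}\label{probdry}
For every $t_0\in(0,T]$, $R\ge1$ and every interval $I$ of length $1$,
$$\lim_{\eta\to0}\int_I\int_{-R}^R\big(-h\,\p_\eta h\big)_+(E+i\eta;x_0,t_0)\,dE\,dx_0=0 .$$
\end{pro}
\begin{proof}
Fix $K\ge1$ and $\eta\le1$, and let $r,\tilde r$ be given by (A3). For a function $w(x,s)$, write
$$[w](x_0)=\sum_\pm\int_0^{t_0}w\big(x_0\pm K(t_0-s),s\big)\,ds .$$
For $z=E+i\eta$ with $|E|\le R$, set
$$a=[r+\tilde r],\qquad c=\big[(|\p_tN|-K\p_xN)_++(|\p_t\tilde N|-K\p_x\tilde N)_+\big].$$
Then $a$ does not depend on $E$, we have $\int_{-R}^Rc\,dE\le a$ a.e., and
$$\int_Ia\,dx_0\le2T\big(\|r\|_{L^\infty_tL^1_\ul}+\|\tilde r\|_{L^\infty_tL^1_\ul}\big).$$

We claim that for each such $z$ and a.e.\ $x_0$,
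\begin{equation}\label{pt}
(-h\,\p_\eta h)_+\le\iint_{\mathcal C}(|J|+|\tilde J|)+2a|\p_\eta h|+2c|h|\qquad\text{at }(x_0,t_0).
\end{equation}
To see this, mollify $X,N,\tilde X,\tilde N$ in $x$ only. By (A1) the results are locally Lipschitz in $(x,t)$, and they still agree at $t=0$. By convexity, $(|\p_tX|-K\p_xX)_+$ computed for the mollified function is at most the mollification of the original quantity, and similarly for the other three functions.

The derivative in $s$ along the right side of $\mathcal C$ is $\p_t-K\p_x$, and along the left side it is $\p_t+K\p_x$. Integrating up to the apex, we see that Lemma \ref{lemcone} applies, with $a$ and $c$ replaced by their mollifications in $x_0$. We then remove the mollification. The functions converge locally uniformly, the Jacobians converge in $L^1_\loc$ by (A1), and the mollifications of $a$ and $c$ converge a.e. This proves \eqref{pt}.

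By (A2), $\sup_{|E|\le R}|h|$ and $\int_{-R}^R|\p_\eta h|\,dE$ are bounded for $x_0\in I$, independently of $\eta$ and $K$. Let $Q_K$ be the union of the cones with $x_0\in I$. Integrating \eqref{pt} gives
$$\int_I\int_{-R}^R(-h\,\p_\eta h)_+\le\int_{-R}^R\iint_{Q_K}(|J|+|\tilde J|)+C\big(\|r\|_{L^\infty_tL^1_\ul}+\|\tilde r\|_{L^\infty_tL^1_\ul}\big),$$
with $C$ independent of $\eta$ and $K$. We let $\eta\to0$ and then $K\to\infty$, and conclude by (A4) and (A3).
\end{proof}

\subsection{Proof of Theorem \ref{th2}}
Fix $t_0$. By Proposition \ref{probdry} and a diagonal argument, there is a sequence $\eta_k\to0$ such that, for a.e.\ $x_0$ and all $R$,
$$\int_{-R}^R(-h\,\p_\eta h)_+(E+i\eta_k;x_0,t_0)\,dE\to0 .$$
We fix such an $x_0$, regard $h$ as a function of $z$, and take $\eta=\eta_k$ in \eqref{green}. The first term on the right has nonpositive upper limit. The second tends to $0$, because $h$ is bounded on bounded sets and $\p_\eta\phi=0$ on the real axis. We obtain the modulated energy inequality
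\begin{equation}\label{mei}
\int_\HH\phi\,|\nabla_zh|^2\le\frac12\int_\HH h^2\Delta\phi .
\end{equation}

It remains to remove the cut-off. By \eqref{mei}, the even extension of $h^2$ to $\C$ is subharmonic in the sense of distributions. Its upper semicontinuous representative $w$ agrees with it off the real axis. By (A2), $0\le w\le C(1+|z|)^3$, and $w\to0$ at infinity outside the two sectors $|\arg(\pm z)|<\pi/8$.

These sectors have opening $\pi/4$, and the order of growth is $3<4$. By the Phragm\'en--Lindel\"of principle \cite[Section 2.3]{Ra}, $w$ is bounded in them as well. A subharmonic function which is bounded on $\C$ is constant, so $w=0$. Thus $h(\cdot;x_0,t_0)=0$ for a.e.\ $x_0$, and for all $x_0$ by continuity.\qed

\subsection{Proof of Theorem \ref{th1}}
Let $X$ be any limit point given by Proposition \ref{procomp}. It is admissible, and $X(z;x,0)=\int_0^x\ga^0$ by \eqref{init}. By Theorem \ref{th2} there is only one such function. Hence the whole family converges, and the conclusions follow from Proposition \ref{procomp}.\qed

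\section{The three classical regimes}\label{sec5}

\subsection{Initial data}

\begin{lem}\label{leminit}
Let $u_\ep$ satisfy \eqref{kdv} and \eqref{H}, and let $u_\ep(0)$ be a modulated wave with measurable parameters $\lambda(x)$. Then \eqref{init} holds with $\ga^0(z;x)=\re p(z;\lambda(x))$.
\end{lem}
\begin{proof}
Fix $z$. For a potential $U$, let $F_\ell(U)$ be the average over $[0,\ell]$ of the function $\ga_\ep$ in \eqref{defga}, computed for $-\p_y^2+U$. Since $b_\pm=\mp(\log I_\pm)'$, \eqref{BA} gives
$$|F_\ell(U)-\re p(z;\lambda)|\le C(\lambda)/\ell\qquad\text{for }U\in\mathcal T(\lambda).$$
If bounded potentials $U_k$ converge in $L^1_\loc$ to a bounded potential $U$, then their Weyl functions converge locally uniformly, because the Weyl disks of $U$ shrink to a point \cite[Chap.~9]{CL}. In that case $F_\ell(U_k)\to F_\ell(U)$.

Take any sequence $\ep\to0$. We extract a subsequence along which $\ga_\ep(z;\cdot,0)$ has a weak limit $\ga^0$ in $L^4_\loc$, and along which \eqref{modw} holds for a.e.\ $x$ and all $\ell$. Let $U_{\ep,x}=u_\ep(x+\ep\,\cdot,0)$. By compactness of $\mathcal T(\lambda(x))$, for a.e.\ $x$,
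$$\limsup_{\ep\to0}|F_\ell(U_{\ep,x})-\re p(z;\lambda(x))|\le C(\lambda(x))/\ell .$$
On the other hand, $F_\ell(U_{\ep,x})$ is the average of $\ga_\ep(z;\cdot,0)$ over $[x,x+\ep\ell]$, so as a function of $x$ it also converges weakly to $\ga^0$. By Egorov's theorem, $|\ga^0-\re p|\le C(\lambda(x))/\ell$ a.e. It remains to let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Fix $T$. By well-posedness in $L^2$, for each $\ep$ there is a smooth solution within distance $\ep$ of $u_\ep$ in $C([0,T];L^2)$. We may therefore assume \eqref{H}. Since $u_\ep(0)\to u_0$ in $L^1_\loc$ and translations are continuous in $L^1_\loc$, \eqref{modw} holds with $n=0$ and $\lambda_0=u_0$. In that case $p=\sqrt{\lambda_0-z}$. We conclude by Lemma \ref{leminit} and Theorem \ref{th1}.
\end{proof}

\subsection{Proof of Corollaries \ref{cor2} and \ref{cor3}}
We treat the two corollaries together. For Whitham's equations, set
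$$\ga=\re p,\qquad\sigma=\re q,\qquad Z=\Sigma .$$
For the gas, set
$$\ga=\ga_f,\qquad\sigma=-4\re\ka^3+\int G(\ka,\nu)s(\nu)f(\nu)\,d\nu,\qquad Z=[-\mu_2^2,-\mu_1^2]\cup[0,\infty).$$
In both cases $\p_t\ga=\p_x\sigma$. So there is a function $X$, locally Lipschitz in $(x,t)$ and harmonic in $z$, with $\p_xX=\ga$, $\p_tX=\sigma$ and $X(z;0,0)=0$. Its initial value is the one in Theorem \ref{th1}, by Lemma \ref{leminit} in the first case and by assumption in the second.

It suffices to prove that $X$ is admissible. Indeed, Theorem \ref{th1} then identifies it with the limit, and \eqref{ubar} gives the stated values of $\bar u$. All the bounds below are uniform in $(x,t)$.

\smallskip
{\it Step 1: structure of $\ga$ and $\sigma$.} Extended evenly in $\eta$, both functions are continuous on $\C$, bounded on bounded sets, and harmonic off $Z$. For large $|z|$,
\begin{equation}\label{inf}
\ga=\re\big(\ka\,(1+O(z^{-1}))\big),\qquad\sigma=-4\re\big(\ka^3(1+O(z^{-2}))\big),
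\end{equation}
where the remainders are power series in $1/z$ with real coefficients. This gives (A1) and the first and third parts of (A2).

On $\Sigma$ in the first case, and on $[0,\infty)$ in the second, we have $\ga=\sigma=0$. In the second case, the equation for $s$ in \eqref{el} says exactly that
\begin{equation}\label{eos}
\sigma=-s\ga\qquad\text{a.e.\ on }[-\mu_2^2,-\mu_1^2].
\end{equation}
Moreover $G(\ka,\nu)=2\log|\ka+\nu|-\log|z+\nu^2|$. So near that interval, up to even harmonic functions,
\begin{equation}\label{logp}
\ga=\int\log|z+\nu^2|\,f\,d\nu,\qquad\sigma=-\int\log|z+\nu^2|\,sf\,d\nu .
\end{equation}

\smallskip
{\it Step 2: proof of {\rm(A3)} and end of the proof of {\rm(A2)}.} We may assume that $R$ is large. We claim that for $K\ge K_0(R)$, the functions $w_\pm=K\ga\pm\sigma$ are nonnegative and subharmonic in the disk $|z|<2R$.

On the circle $|z|=2R$, \eqref{inf} and $|\eta|\le2|\ka|\re\ka$ give $\ga\ge\frac12\re\ka$ and $|\sigma|\le C_R\re\ka$. On $Z$, we have $|\sigma|\le C\ga$ by Step~1. Thus $w_\pm\ge0$ by the maximum principle. The sub-mean value property is trivial where $w_\pm=0$. At the remaining points of $Z$ it follows from \eqref{logp}, since $(K\mp s)f\ge0$. This proves the claim.

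In the disk $|z|<7R/4$, the Riesz decomposition writes $w_\pm$ as the sum of two terms. One is the logarithmic potential of a nonnegative measure on the real axis, of bounded mass. The other is an even harmonic function, bounded in $L^1$. Hence, for $|E|\le R$ and $0<\eta\le1$,
$$w_\pm\ge0,\qquad\p_\eta w_\pm\ge-C_{K,R}\,\eta,\qquad\int_{-R}^R|\p_\eta w_\pm|\,dE\le C_{K,R}.$$
The first two inequalities give (A3) for $K\ge K_0(R)$, with $r=C_{K,R}\,\eta$. The third, with $K=K_0(R)$, bounds $\int_{-R}^R(|\p_xN|+|\p_tN|)\,dE$. This gives the remaining part of (A2), and allows us to take $r$ constant when $K<K_0(R)$.

\smallskip
{\it Step 3: proof of {\rm(A4)}.} We have $J=\ga\,\p_\eta\sigma-\sigma\,\p_\eta\ga$. For a.e.\ $(x,t)$, as $\eta\to0$, the functions $\ga,\sigma$ converge locally uniformly in $E$, and $\p_\eta\ga,\p_\eta\sigma$ converge in $L^1_\loc(dE)$. Indeed, the latter have at most inverse square root singularities, apart from the Poisson integrals of bounded densities coming from \eqref{logp}.

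The limit of $J$ vanishes for a.e.\ $E$. Off $Z$ this is because $\p_\eta\ga=\p_\eta\sigma=0$. On $\Sigma$, respectively $[0,\infty)$, it is because $\ga=\sigma=0$. On $[-\mu_2^2,-\mu_1^2]$, it is because $\sigma=-s\ga$ by \eqref{eos} and $\p_\eta\sigma=-s\,\p_\eta\ga$ by \eqref{logp}.

Finally, $\int_{-R}^R|J|\,dE$ is bounded by Step~2, so (A4) follows by dominated convergence in $(x,t)$.\qed

\begin{thebibliography}{GGJMM}

\bibitem[Ag]{Ag} A. Aggarwal, Effective velocities in the Toda lattice, preprint (2025).

\bibitem[BCDF]{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents, {\it Phys. Rev. Lett.} {\bf 117} (2016), 207201.

\bibitem[BDE]{BDE} T. Bonnemain, B. Doyon, G. El, Generalized hydrodynamics of the KdV soliton gas, {\it J. Phys. A} {\bf 55} (2022), 374004.

\bibitem[BDS]{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, One-dimensional hard rod caricature of hydrodynamics, {\it J. Stat. Phys.} {\bf 31} (1983), 577--616.

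\bibitem[BS]{BS} J. L. Bona, R. Smith, The initial-value problem for the Korteweg--de Vries equation, {\it Philos. Trans. Roy. Soc. London A} {\bf 278} (1975), 555--601.

\bibitem[Bo]{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, {\it Geom. Funct. Anal.} {\bf 3} (1993), 209--262.

\bibitem[CDY]{CDY} O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Emergent hydrodynamics in integrable quantum systems out of equilibrium, {\it Phys. Rev. X} {\bf 6} (2016), 041065.

\bibitem[CG]{CG} T. Claeys, T. Grava, Universality of the break-up profile for the KdV equation in the small dispersion limit using the Riemann--Hilbert approach, {\it Comm. Math. Phys.} {\bf 286} (2009), 979--1009.

\bibitem[CL]{CL} E. A. Coddington, N. Levinson, {\it Theory of Ordinary Differential Equations}, McGraw-Hill, 1955.

\bibitem[CS]{CS} D. A. Croydon, M. Sasada, Generalized hydrodynamic limit for the box-ball system, {\it Comm. Math. Phys.} {\bf 383} (2021), 427--463.

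\bibitem[DVZ]{DVZ} P. Deift, S. Venakides, X. Zhou, New results in small dispersion KdV by an extension of the steepest descent method for Riemann--Hilbert problems, {\it Int. Math. Res. Not.} (1997), no. 6, 285--299.

\bibitem[DSY]{DSY} B. Doyon, H. Spohn, T. Yoshimura, A geometric viewpoint on generalized hydrodynamics, {\it Nucl. Phys. B} {\bf 926} (2018), 570--583.

\bibitem[DS]{DS} W.-P. D\"ull, G. Schneider, Validity of Whitham's equations for the modulation of periodic traveling waves in the NLS equation, {\it J. Nonlinear Sci.} {\bf 19} (2009), 453--466.

\bibitem[El]{El} G. A. El, The thermodynamic limit of the Whitham equations, {\it Phys. Lett. A} {\bf 311} (2003), 374--383.

\bibitem[FFM]{FFM} H. Flaschka, M. G. Forest, D. W. McLaughlin, Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation, {\it Comm. Pure Appl. Math.} {\bf 33} (1980), 739--784.

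\bibitem[Ge]{Ge} P. G\'erard, The zero dispersion limit for the Benjamin--Ono equation on the line, {\it C. R. Math. Acad. Sci. Paris} {\bf 362} (2024), 619--634.

\bibitem[GH]{GH} F. Gesztesy, H. Holden, {\it Soliton Equations and Their Algebro-Geometric Solutions, Vol. I}, Cambridge University Press, 2003.

\bibitem[GGJM]{GGJM} M. Girotti, T. Grava, R. Jenkins, K. McLaughlin, Rigorous asymptotics of a KdV soliton gas, {\it Comm. Math. Phys.} {\bf 384} (2021), 733--784.

\bibitem[GGJMM]{GGJMM} M. Girotti, T. Grava, R. Jenkins, K. McLaughlin, A. Minakov, Soliton versus the gas: Fredholm determinants, analysis, and the rapid oscillations behind the kinetic equation, {\it Comm. Pure Appl. Math.} {\bf 76} (2023), 3233--3299.

\bibitem[HD]{HD} F. H\"ubner, B. Doyon, A new quadrature for the generalized hydrodynamics equation and absence of shocks in the Lieb--Liniger model, preprint (2024).

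\bibitem[JM]{JM} R. Johnson, J. Moser, The rotation number for almost periodic potentials, {\it Comm. Math. Phys.} {\bf 84} (1982), 403--438.

\bibitem[KV]{KV} R. Killip, M. Vi\c{s}an, KdV is well-posed in $H^{-1}$, {\it Ann. of Math.} {\bf 190} (2019), 249--305.

\bibitem[Ko]{Ko} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in {\it Stochastic Analysis (Katata/Kyoto, 1982)}, North-Holland, 1984, 225--247.

\bibitem[LL]{LL} P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I, II, III, {\it Comm. Pure Appl. Math.} {\bf 36} (1983), 253--290, 571--593, 809--829.

\bibitem[Ra]{Ra} T. Ransford, {\it Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem[Se1]{Se1} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, {\it J. Amer. Math. Soc.} {\bf 30} (2017), 713--768.

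\bibitem[Se2]{Se2} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix by M. Duerinckx and S. Serfaty, {\it Duke Math. J.} {\bf 169} (2020), 2887--2935.

\bibitem[Sp]{Sp} H. Spohn, {\it Hydrodynamic Scales of Integrable Many-Body Systems}, World Scientific, 2024.

\bibitem[Ta]{Ta} L. Tartar, Compensated compactness and applications to partial differential equations, in {\it Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol. IV}, Pitman, 1979, 136--212.

\bibitem[V1]{V1} S. Venakides, The zero dispersion limit of the Korteweg--de Vries equation for initial potentials with nontrivial reflection coefficient, {\it Comm. Pure Appl. Math.} {\bf 38} (1985), 125--155.

\bibitem[V2]{V2} S. Venakides, The zero dispersion limit of the Korteweg--de Vries equation with periodic initial data, {\it Trans. Amer. Math. Soc.} {\bf 301} (1987), 189--226.

\bibitem[W]{W} G. B. Whitham, Non-linear dispersive waves, {\it Proc. Roy. Soc. London A} {\bf 283} (1965), 238--261.

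\bibitem[Z]{Z} V. E. Zakharov, Kinetic equation for solitons, {\it Sov. Phys. JETP} {\bf 33} (1971), 538--541.

\end{thebibliography}
\end{document}
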